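\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=27mm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\Sph{{\mathbb S}^2}
\def\cP{{\mathcal P}}
\def\cM{{\mathcal M}}
\def\cG{{\mathcal G}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cT{{\mathcal T}}
\def\cW{{\mathcal W}}
\def\cD{{\mathcal D}}
\def\fm{{\mathfrak m}}
\def\bb{{\mathsf b}}
\def\qq{{\mathsf q}}
\def\sG{{\mathsf G}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\title[Quantum ergodicity for small periodic scatterers]{The Transition to Quantum Ergodicity for Bloch Eigenmodes of Small Periodic Scatterers}
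\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Place identical smooth scatterers of radius $r\to0$ on a cubic lattice in $\RR^3$, and consider the Bloch eigenmodes whose energy $\lambda$ is comparable with the height of the potential. We prove that, for a typical shape of the scatterer, almost all of them equidistribute in phase space as soon as $r\sqrt\lambda\to\infty$, however slowly. If $r\sqrt\lambda$ is of order one then, for every shape, they localise on boundedly many momenta. The localisation found by Griffin for point scatterers therefore gives way to quantum ergodicity exactly when the scatterers outgrow the wavelength. We assume neither classical ergodicity nor any conjecture on lattice points.
\end{abstract}

\maketitle

\section{Introduction}

A quantum particle of energy $\lambda$ moves through a cubic crystal of identical scatterers of radius $r$. Do its eigenmodes spread over all directions of motion? Two extreme cases are understood. If the scatterers have fixed size and the classical motion is ergodic, then almost all eigenfunctions equidistribute, by Shnirelman's theorem and its extensions \cite{Sh,HMR,ZZ}. The opposite extreme is the point scatterer of \v{S}eba \cite{Seba}. There equidistribution in position is known \cite{RU,Y1}, and on the square and cubic tori, whose spectra are highly degenerate, the new eigenfunctions also equidistribute in momentum \cite{KU1,Y2}. Without the degeneracy they localise. Kurlberg and Uebersch\"ar \cite{KU2} proved this for Diophantine $2$-tori, following Keating, Marklof and Winn \cite{KMW}. Griffin \cite{Gr} proved partial localisation for Bloch eigenmodes of the cubic lattice with Diophantine quasimomentum. See \cite{Lu,Ve} for recent work on point scatterers.

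A point scatterer stands for a scatterer that is small compared with the wavelength, and one would like to know at what size localisation is replaced by ergodicity. Physicists have studied small scatterers of finite size numerically and by periodic orbit expansions, mainly for their spectra \cite{SC,DV,RF}. Rigorous work on a lattice of small scatterers has concerned transport. The classical limit is due to Marklof and Str\"ombergsson \cite{MS}. Griffin and Marklof treated the quantum problem with $r\sqrt\lambda\asymp1$, to second order in the coupling \cite{GM1} and, assuming a generalised Berry--Tabor conjecture, to all orders \cite{GM2}. We know of no theorem giving momentum equidistribution of these eigenmodes when $r$ decays like a power of $\lambda$. The usual proof of quantum ergodicity follows a wave packet through many collisions, and this is impossible here. The mean free path is $r^{-2}$ and a scatterer diffracts through an angle $1/(r\sqrt\lambda)$. So for $r\ll\lambda^{-1/8}$ a wave packet is already wider than a scatterer after a single flight.

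In this paper we show that the transition occurs at $r\sqrt\lambda\asymp1$. Quantum ergodicity holds in the whole range $\lambda^{-1/2}\ll r\ll1$, and it fails when $r\asymp\lambda^{-1/2}$. Eigenmodes are counted with Lebesgue measure on the quasimomentum. The equidistribution statement holds in probability with respect to a random perturbation of the shape of the scatterer. This perturbation may be arbitrarily small in $C^\infty$, does not depend on $r$ or $\lambda$, and is the same at every lattice site, so the crystal remains exactly periodic. We do not obtain a rate, nor the result for a prescribed shape.

The proof has three parts. First, a wave almost never returns to a trajectory along which it has already crossed a scatterer. Its first collision therefore sees randomness that the later ones do not, and this removes interference without any need to describe the flights. Second, it follows that near a scatterer any family of eigenmodes is described by a density on classical rays. Green's formula, applied to plane waves of almost exactly the right energy, forces this density to be constant. Third, we carry this conclusion from the scatterer to the rest of the cell.

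Several tools are borrowed. The truncation in Section \ref{s:trunc} follows \cite{RU,KU2,Gr}. Averaging over perturbations has been used to equidistribute propagated states on negatively curved manifolds \cite{ER,IV}, and non-local random perturbations are known to produce equidistributed eigenfunctions \cite{CG}. We also use spectral averaging as in \cite{SW}, gluing of resolvents as in \cite{DaV}, a telescoping estimate like the hybrid argument of \cite{BBBV}, and second moments over a random lattice shift as in \cite{CLM}.

\section{Setup}

We measure length in units of the radius of the scatterer. Let $B_R$ be the open ball of radius $R$ about $0$ and put $B=B_1$. For $0<h\le1$ and large $L$ let
\[
H=H_0+\sum_{m\in\ZZ^3}V(x-Lm),\qquad H_0=-\tfrac12h^2\Delta ,
\]
where $V$ is smooth, real and supported in $\overline B$. If the lattice is rescaled to $2\pi\ZZ^3$, the energy $E$ of $H$ corresponds to
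\[
r=2\pi/L,\qquad r\sqrt\lambda=\sqrt{2E}/h .
\]

The shape of the scatterer is
\[
V=V_*+\sum_{j\ge0}\theta_jW_j ,
\]
where the $\theta_j$ are independent and uniform on $[-1,1]$. We write $\PP$ and $\EE$ for probability and expectation in $\theta$. The real functions $V_*,W_j\in C^\infty(\RR^3)$ are supported in $\overline B$, are fixed once and for all, and satisfy:
\begin{enumerate}
\item[(W1)] $\sum_j\|W_j\|_{C^n}<\infty$ for every $n$, and $W_0>0$ on $B$;
\item[(W2)] for every ball $B'\subset B$, each function in $C_c^\infty(B')$ is a $C^\infty$ limit of finite linear combinations of those $W_j$ that are supported in $B'$.
\end{enumerate}
Such families exist for any $V_*$, and they can be multiplied by any small constant. Let $\cW$ be the space of finite linear combinations of the $W_j$. For $W\in\cW$, adding $tW$ to $V$ translates finitely many $\theta_j$. Hence
\begin{equation}\label{shift}
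V\mapsto V+tW\ \text{ changes the law of $\theta$ by $O_W(|t|)$ in total variation.}
\end{equation}

For $k\in[0,1)^3$ we let $H$ act on functions with $\phi(x+Lm)=e^{2\pi ik\cdot m}\phi(x)$. Norms and inner products, antilinear in the first variable, are taken over the cell $[-L/2,L/2)^3$. Let $\phi_j$ be any measurable choice of orthonormal eigenbasis, with eigenvalues $E_j$. Put
\[
e_p(x)=e^{ip\cdot x/h},\quad \bar p=\frac p{|p|},\quad \Lambda_k=\frac{2\pi h}L(\ZZ^3+k),\quad \hat\phi(p)=L^{-3/2}\langle e_p,\phi\rangle\quad(p\in\Lambda_k).
\]
Given an energy $E$, we measure the distance of $p$ from the energy shell by $s_p$, and for $\beta\in\cL=\frac{2\pi}L\ZZ^3$ we define $\sigma_\beta$, as follows:
\[
s_p=\frac{L^3}h\Big(\frac{|p|^2}2-E\Big),\qquad \sigma_\beta(p)=s_{p+h\beta}-s_p=L^3\big(\beta\cdot p+\tfrac12h|\beta|^2\big).
\]
A pair $(p,s)\in\RR^3\times\RR$ determines $(E,k)$ through $p\in\Lambda_k$ and $s_p=s$, and
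\begin{equation}\label{unfold}
\iint h^2\sum_{p\in\Lambda_k}F(p,s_p)\,dE\,dk=(2\pi)^{-3}\iint F(p,s)\,dp\,ds .
\end{equation}

Fix a compact interval $I\subset(0,\infty)$ of positive length, and a compact spherical shell $\cP\subset\RR^3\setminus\{0\}$ whose interior contains $\{p:|p|^2/2\in I\}$. The average over eigenmodes is
\[
\Av F=\frac1{\mathcal N}\int\sum_{E_j\in I}F(\phi_j)\,dk,\qquad \mathcal N=\int\#\{j:E_j\in I\}\,dk .
\]
Finally, fix a smooth periodic weight $\Gamma$ with $\Gamma=1$ on $B_{20}$, $\Gamma\asymp e^{-|x|}+L^{-3}$ on the cell, and $|\partial^\alpha\Gamma|\le C_\alpha\Gamma$, all uniformly in $L$.

\section{Statement of Results}

For $a\in C^\infty(\RR^3/\ZZ^3\times\Sph)$ define $\Op(a)e_p=a(x/L,\bar p)e_p$, as in \cite{Gr}. Let $\langle a\rangle$ be the mean of $a$ and put
\[
D(a)=\Av\big|\langle\phi,\Op(a)\phi\rangle-\langle a\rangle\big| .
\]
The first theorem holds for every shape and is proved in Section \ref{s:loc}.

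\begin{thm}\label{thm1}
The following hold uniformly in $\theta$ and in $0<h\le1$.
\begin{enumerate}
\item[(i)] If $a$ depends on position only, then $D(a)\to0$ as $L\to\infty$.
\item[(ii)] For every $\eps>0$ there is $K$ such that, for $L\ge K$, a proportion at least $1-\eps$ of the eigenmodes have mass at least $1-\eps$ on a set of at most $Kh^{-2}$ plane waves.
\end{enumerate}
\end{thm}

The second theorem is the main result. Its proof occupies Sections \ref{s:coll}--\ref{s:mom}.

\begin{thm}\label{thm2}
For every $a\in C^\infty(\RR^3/\ZZ^3\times\Sph)$,
\[
\lim_{h\to0,\ L\to\infty}\EE\,D(a)=0 .
\]
No relation between $h$ and $L$ is required.
\end{thm}

\begin{cor}\label{cor}
Let $L_n\to\infty$ and $0<h_n\le1$. Then $D(a)\to0$ in probability for all $a$ if and only if $h_n\to0$, that is, if and only if $r\sqrt\lambda\to\infty$.
\end{cor}

\section{Truncation}\label{s:trunc}

The estimates of this section are uniform in $\theta$ and $h$. Comparison with the free heat kernel gives $\sum_{E_j\in I}|\phi_j(x)|^2\le Ch^{-3}$. Also
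\begin{equation}\label{quasi}
\|(H-|p|^2/2)e_p\|\le CL^{-3/2}\|e_p\| .
\end{equation}
These two facts show that $\mathcal N\asymp(L/h)^3$. For measurable $A\subset\RR^3$ we therefore have
\begin{equation}\label{basic}
\Av\|\Gamma^{1/2}\phi\|^2\le\frac C{L^3},\qquad \Av\sum_{p\in A}|\hat\phi(p)|^2\le C|A|,\qquad \Av\sum_{p\notin\cP}|\hat\phi(p)|^2\le\frac C{L^3}.
\end{equation}
The second bound uses $\sum_j|\hat\phi_j(p)|^2=1$, and the third uses $(H_0-E)\phi=-V\phi$.

Call $p\in\cP$ \emph{$M$-sparse} if
\[
\#\{\beta\in\cL:|\beta|\le1,\ |\sigma_\beta(p)|\le2^i\}\le M2^{3i/2}\qquad\text{for all integers }i\ge0 .
\]
By Lemma \ref{A1}(i), the other points of $\cP$ have measure $O(1/M)$. For $X\ge1$, a ball of radius $h/2$ contains $O(MX^{3/2})$ $M$-sparse points of $\Lambda_k$ with $|s_p|\le X$. If the functions $g_p$ lie in a bounded subset of $C_c^\infty(B_{10})$, then $|\langle g_pe_p,g_{p'}e_{p'}\rangle|\le C(1+|p-p'|/h)^{-4}$. Schur's test gives
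\begin{equation}\label{bessel}
\sum_{p\ M\text{-sparse},\ |s_p|\le X}|\langle g_pe_p,v\rangle|^2\le CMX^{3/2}\|v\|^2_{L^2(B_{10})}.
\end{equation}

\begin{lem}\label{trunc}
Let $s_p$ be computed at the eigenvalue of $\phi$. For $X\ge1$,
\[
\Av\sum_{|s_p|>X}|\hat\phi(p)|^2\le C(X^{-1/4}+L^{-3}).
\]
\end{lem}

\begin{proof}
Let $\chi\in C_c^\infty(B_2)$ equal $1$ on $B$ and put $\phi'=(1-\chi)\phi$. By \eqref{basic} we may replace $\phi$ by $\phi'$ and keep only the $M$-sparse $p$, at a cost $O(M^{-1}+L^{-3})$. From $(H_0-E)\phi'=-[H_0,\chi]\phi$ we get $s_p\hat\phi'(p)=L^{3/2}\langle g_pe_p,\phi\rangle$, with $g_p$ bounded in $C_c^\infty(B_2)$. By \eqref{bessel} and \eqref{basic}, the range $|s_p|\asymp2^i$ contributes $O(M2^{-i/2})$. Sum over $i$ and take $M=X^{1/4}$.
\end{proof}

\section{Equidistribution in Position Space and Localisation in Momentum Space}\label{s:loc}

\begin{proof}[Proof of Theorem \ref{thm1}]
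Let $a(y,\omega)=e^{2\pi im\cdot y}a_m(\omega)$ with $m\ne0$, and put $\beta=2\pi m/L$. Then
\[
|\langle\phi,\Op(a)\phi\rangle|\le\|a_m\|_\infty\sum_p|\hat\phi(p)||\hat\phi(p+h\beta)| .
\]
The set of $p\in\cP$ with $|\sigma_\beta(p)|\le2X$ has measure $O(X/L^2)$. For any other $p\in\cP$, one of $|s_p|$ and $|s_{p+h\beta}|$ exceeds $X$. Taking $X=L$ in Lemma \ref{trunc} and using \eqref{basic}, we get $D(a)\le CL^{-1/8}\|a_m\|_\infty$. Fourier expansion now proves (i). It also reduces Theorem \ref{thm2} to observables that depend on direction only.

For (ii), let $A(\phi)=\{p\in\Lambda_k\cap\cP:|s_p|\le X\}$, and assume $\eps<1/2$. If $X$ and $L$ are large, a proportion $1-\eps/2$ of the eigenmodes have mass at least $1-\eps$ on $A(\phi)$. If $\#A(\phi)>Kh^{-2}$, then $A(\phi)$ is contained in
\[
\big\{p\in\cP:\#\{\beta\in\cL:|\beta|\le C/h,\ |\sigma_\beta(p)|\le2X\}>Kh^{-2}\big\}.
\]
This set has measure $O(X/K)$ by Lemma \ref{A1}(i). By \eqref{basic}, only a proportion $O(X/K)$ of the eigenmodes have half of their mass on it.
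\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Sufficiency is Theorem \ref{thm2}. Suppose $h_n$ is bounded below along a subsequence. By Theorem \ref{thm1}(ii) there is $c>0$ such that half of the eigenmodes have mass at least $c$ on a single plane wave. Take a finite smooth partition of unity $(a_i)$ on $\Sph$ with $\langle a_i\rangle<c/2$. Then $\sum_iD(a_i)\ge c/4$ for every $\theta$.
\end{proof}

\section{Repeated Collisions}\label{s:coll}

From now on $h\to0$ and $L\to\infty$ along a sequence, and we pass to subsequences whenever a limit is needed. We write $a^w$ for the semiclassical Weyl quantisation of $a(x,\xi)$, with kernel cut off near the diagonal. We use defect measures, the WKB construction, and Egorov's theorem for bounded times, for which see \cite{Zw}. The Hilbert--Schmidt norm is $\|\cdot\|_{\rm HS}$.

In this section $E>0$ and $k$ are fixed. Put $P=(H-E)/h$, $P_0=(H_0-E)/h$, $p(\omega)=\sqrt{2E}\,\omega$ and $e_\omega=e_{p(\omega)}$. A \emph{ray} $(\omega,b)$ is a line $b+tp(\omega)$ with $b\perp\omega$ and $|b|<1$. With $x_\perp$ the component of $x$ orthogonal to $\omega$, the \emph{incoming} ($-$) and \emph{outgoing} ($+$) cylinders are
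\[
\mathcal C^\pm_\omega=\{x:|x_\perp|<1,\ 1<\pm x\cdot\omega<6\}.
\]
Let $\Omega\subset\Sph$ be a closed cap, and let the smooth function $g$ be supported in $\mathcal C_\omega^-$ for all $\omega\in\Omega$. Define $T$ on $L^2(\Omega)$ by
\[
Tf=h^{-1}\int_\Omega f(\omega)\,ge_\omega\,d\omega .
\]
Then $\|T\|_{\rm HS}\le C/h$, and $\|T\|\le C$ by Schur's test for $T^*T$. For $\re\delta>0$ and $\re\zeta\ge0$ put
\[
\cM=\delta\Gamma+\zeta W_0+iP,\qquad G=\cM^{-1},\qquad\text{so that}\quad\|\Gamma^{1/2}G\Gamma^{1/2}\|\le1/\re\delta .
\]
A subscript $0$ on $G$ means that $V$ and $\zeta W_0$ are removed. A superscript $\circ$ denotes the operator on $\RR^3$ with a single scatterer and with $\Gamma$ replaced by $1$. The aim of this section is the following result.

\begin{prop}\label{deco}
Let $\alpha=\alpha_h$ be real functions on $\Omega$, independent of $\theta$, uniformly bounded and tending weakly to $0$. Fix $\delta>0$ and $\zeta$, and put $\sG'=T^*(G-G_0^\circ)T$. Then
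\[
h^2\,\EE\Tr(\alpha\,\sG'^*\alpha\,\sG')\to0 .
\]
\end{prop}

With $\sG'(\bar\delta)^*$ in place of $\sG'^*$, this expression is holomorphic and locally uniformly bounded in $\re\delta>0$. By Vitali's theorem we may assume that $\delta$ is real and large.

Let $\chi_1\in C_c^\infty(B_3)$ equal $1$ on $B_2$, and let $\chi_2\in C_c^\infty(B_{11})$ equal $1$ on $B_{10}$. Let $\chi_3$ be a cutoff to $9<|x|<12$ that equals $1$ near $\supp\nabla\chi_2$. Put
\[
S=-[\cM,\chi_2]G^\circ,\qquad U=[\cM,\chi_1]G_0\chi_3 .
\]
Applying $\cM$ shows that $G=\chi_2G^\circ+GS$ on functions supported in $B_{10}$, and that $G=(1-\chi_1)G_0+GU$ on the range of $S$. For small $h$, both $S$ and $U$ have norm $O(1/\delta)$, so these identities can be iterated. Backward rays from the incoming cylinder miss $\overline B$, so $T^*G^\circ=T^*G_0^\circ+o(1)$. We obtain
\begin{equation}\label{series}
\sG'=\sum_{n\ge1}\mathcal O\,S(US)^{n-1}T+o(1)
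\end{equation}
in operator norm, where $\mathcal O$ is bounded and independent of $\theta$. By ellipticity, cutoffs to bounded $|\xi|$ on both sides change $S$ by $O(h)$, and we include them in $S$. We write $S(V)$ when the potential matters.

We need only one property of $U$, namely that it conserves momentum. Translation by $hv$ multiplies $\Gamma$ by $1+O(h)$. By the resolvent identity it therefore changes $U$ by $O(h)$, for each fixed $v$. Hence
\begin{equation}\label{flight}
\|[U,m(hD)]\|\to0\qquad(m\in C_c^\infty(\RR^3)).
\end{equation}
All sources lie in a fixed shell $\mathcal A=\{1+\kappa\le|x|\le10\}$. A \emph{flight} is any bounded sequence of operators $L^2(B_{20})\to L^2(\mathcal A)$ that is independent of $\theta$ and satisfies \eqref{flight}. A \emph{word} of length $n$ is a product
\[
Z=SU_{n-1}S\cdots U_1S,
\]
acting on $L^2(\mathcal A)$, in which the $U_j$ are flights. We write $Z=Z'S$, and $Z_j$ for the word of length $j$ at the right end of $Z$.

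\subsection*{Classical trajectories}
A point $z=(x,\xi)$ over $\mathcal A$ is \emph{hitting} if its forward half-line meets $B$. We regard functions of rays as functions of hitting points. Let $\xi_-(z)$ and $\xi_+(z)$ be the initial and final momenta of the trajectory of $|\xi|^2/2+V$ through $z$. By Liouville's theorem, almost no ray is trapped. Almost no ray retraces itself, because such a trajectory passes through $\xi=0$, and the flow-out of $\{\xi=0\}$ has dimension at most $4$.

Let $\cK$ be a compact set of rays. There is $t_1>0$ with the following property, for all $\theta$ and $\omega$. The trajectories of direction $\omega$ near $\cK$, followed until time $3t_1$ after entering $B$, foliate a region without caustics. We call these pieces \emph{initial segments}. On this region $b$ is a smooth function of $x$, and $p(\omega)\cdot x$ continues to a solution $\Phi$ of $|\nabla\Phi|^2/2+V=E$. Differentiating this equation shows that $\partial_\omega\Phi$ is constant along each segment. It also shows that, for the potential $V+\tau W$,
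\begin{equation}\label{eik}
\partial_\tau\Phi(x)=-\int W\,dt ,
\end{equation}
where the integral runs along the segment up to $x$.

\subsection*{Two-point measures}
Let $A$ be a sequence of $\theta$-dependent operators, localised in a compact part of phase space, with $h\|A\|_{\rm HS}\le C$. Put $\|A\|_*^2=\lim h^2\EE\|A\|_{\rm HS}^2$. The defect measure of the kernel of $hA$ is a measure $\fm[A]$ on triples $(\theta,z',z)$, characterised by
\[
\Big\|\sum_i(a'_i)^wA\,a_i^w\Big\|_*^2=\int\Big|\sum_ia_i'(z')a_i(z)\Big|^2d\fm[A].
\]
The symbols may depend continuously on $\theta$. For each Borel set $N$, the map $A\mapsto\fm[A](N)^{1/2}$ is a seminorm bounded by $\|A\|_*$.

If $a$ is supported over $\mathcal A$, then $Sa^w(1+iP_0)$ is bounded. Moreover $h\|(1+iP_0)^{-1}a^w\|_{\rm HS}$ tends to a constant times the $L^2$ norm of $a$ on the energy shell. So $\fm[Z]$ is defined for every word, and its marginal in $(\theta,z)$ is at most a constant times $\PP\otimes{}$Liouville measure. By ellipticity and \eqref{flight}, $z'$ lies on the energy shell both for $Z$ and for $UZ$.

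Let $f,f',f''$ be smooth vector-valued functions on phase space. Say that a bounded sequence $R$ \emph{carries $f$ to $f'$} if $(m\circ f')^wR-R(m\circ f)^w\to0$ in norm for all test functions $m$. Apply the definition of $\fm$ to symbols that are functions of $f'$ and $f''$. It shows that the image of $\fm[RA]$ under $(f'(z'),f''(z))$ is at most a constant times the image of $\fm[A]$ under $(f(z'),f''(z))$. The same argument works on the right. Thus
\begin{equation}\label{carry}
\begin{aligned}
\fm[RA]\{f'(z')=f''(z)\}&\le C\,\fm[A]\{f(z')=f''(z)\},\\
\fm[AR]\{f''(z')=f(z)\}&\le C\,\fm[A]\{f''(z')=f'(z)\}.
\end{aligned}
\end{equation}
Flights carry $\xi$ to $\xi$. In $G^\circ=\int_0^\infty e^{-t\cM^\circ}dt$, the times $t>t_0$ contribute $O(e^{-\delta t_0})$ to both $\|S\|$ and $\|S\|_*$. We may therefore discard, with arbitrarily small error, the trajectories that take a long time to leave $B_{11}$. With this understood, Egorov's theorem shows that $S$ carries $\xi_+$ to $\xi$. On sources moving inwards it also carries $\xi$ to $\xi_-$.

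The next lemma finds a part of the potential that only the first collision sees. Let $\mathcal R$ be the set of $(\theta,z',z)$ such that $z$ and $z'$ are hitting and their trajectories coincide as unoriented curves.

\begin{lem}\label{fresh}
Suppose that finitely many words are given, each of which satisfies $\fm[U_jZ_j](\mathcal R)=0$ for all $j$ less than its length. Let $\cK$ be a compact set of rays and let $\eps>0$. Then there are finitely many real functions $\chi_c(\theta,\omega,b)$, smooth and depending on finitely many $\theta_j$, and pairs $W_c\in\cW^2$, with the following properties.
\begin{enumerate}
\item[(a)] $\sum\chi_c^2\le1$, with equality on $\cK$ outside a set of $(\theta,\omega,b)$ of measure $\eps$.
\item[(b)] Near $\supp\chi_c$ the trajectory is not trapped, it meets $\supp W_c$ only before time $5t_1/2$, and $b\mapsto\int W_c\,dt\in\RR^2$ is an embedding.
\item[(c)] For each of the given words and all $\tau_c\in\RR^2$ with $|\tau_c|\le1$,
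\[
\sum_c\big\|\big(Z'(V)-Z'(V-\tau_c\cdot W_c)\big)S(V)\chi_c^w\big\|_*^2\le\eps .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Two trajectories of the same energy that are tangent at some point coincide up to reversal. Otherwise their crossings are isolated in the two time parameters. By Fubini's theorem we can therefore fix $t\in[t_1,2t_1]$ such that the point $y(\theta,\omega,b)$ reached at time $t$ has two properties, for rays near $\cK$. First, almost every trajectory is untrapped and passes through its own point $y$ only once. Second, for each $j$ and $\fm[U_jZ_j]$-almost every $(\theta,z',z)$, the forward trajectory of $z'$ avoids $y(\theta,z)$.

Let $\eps'>0$. Choose $t_0$ with $e^{-\delta t_0}<\eps'$. Then choose $\eta$ so that each $\fm[U_jZ_j]$ gives mass less than $\eps'$ to the triples for which the trajectory of $z'$ comes within $5\eta$ of $y$ before time $t_0$.

Take a point $(\theta,\omega,b)$ with the first property. By (W2) there is a pair $W_c$, supported in a ball of radius less than $\eta$ about $y$, for which (b) holds in a neighbourhood of this point. Shrink the neighbourhood so that $y$ varies by less than $\eta$ on it. Finitely many such neighbourhoods cover a compact set of nearly full measure. A subordinate quadratic partition of unity gives (a).

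Let $0\le a_c\le1$ equal $1$ at the points whose $V$-trajectory comes within $2\eta$ of the centre of the ball by time $t_0$. Let it vanish unless the trajectory comes within $3\eta$. By Duhamel's formula and Egorov's theorem,
\[
\big\|\big(S(V)-S(V-\tau\cdot W_c)\big)(1-a_c^w)\big\|\le C\eps'+o(1).
\]
Now replace the factors of $Z'$ one at a time, starting from the left, so that the factors to the right of the one being replaced still have potential $V$. The $c$-th norm in (c) is then at most
\[
C\sum_j\|a_c^wU_jZ_j\chi_c^w\|_*+C\eps'\|S\chi_c^w\|_* .
\]
The sum of the squares is $O(\eps')$, by the choice of $\eta$ and because $\sum\chi_c^2\le1$.
\end{proof}

\begin{lem}\label{noreturn}
For every word $Z$, the measure $\fm[Z]$ gives no mass to $\{\xi'=-\xi\}$ or to $\{\xi'=\xi,\ z\text{ hitting}\}$. Moreover every word satisfies the hypothesis of Lemma \ref{fresh}.
\end{lem}

\begin{proof}
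We use induction on the length $n$. On $\mathcal R$ either $\xi'=\xi$ or $\xi'=-\xi_+(z)$. Let $j<n$. The first alternative is null for $U_jZ_j$, by induction and \eqref{carry}. For $j\ge2$ write $U_jZ_j=(U_jZ''U_1)S$, where $Z''$ is a word of length $j-1$. By \eqref{carry}, the mass of the second alternative is at most $C\fm[Z'']\{\xi'=-\xi\}=0$. For $j=1$ it vanishes because $\fm[S]$ lives on $\xi'=\xi_+(z)$. So Lemma \ref{fresh} applies to $Z$.

Let $N=\{\xi'=\pm\xi\}$. By (a), the $\fm[Z]$-mass of $N$ over $\cK$ is at most $\sum_c\fm[Z\chi_c^w](N)+C\eps$. Use (c), and then translate the potential by \eqref{shift}. If the $\tau_c$ are small enough, the mass is at most
\[
C\eps+2\sum_c\fm\big[Z'(V)\,S(V_{\tau_c})\chi_c(V_{\tau_c})^w\big](N),\qquad V_\tau=V+\tau\cdot W_c .
\]
Let $n\ge2$, and let $\xi_-^\tau$ be the initial momentum for the potential $V_\tau$. By \eqref{carry}, the $c$-th term is at most a constant times
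\begin{equation}\label{nullset}
\fm[Z']\big\{(\theta,z',z''):\ z''\text{ comes from }\supp\chi_c(V_\tau),\ \ \xi'=\pm\xi_-^\tau(z'')\big\},\qquad\tau=\tau_c .
\end{equation}
The measure here does not depend on $\tau$.

For fixed $\theta$ and $z''$, the map $\tau\mapsto\xi^\tau_-(z'')=p(\omega(\tau))$ is an immersion at the relevant $\tau$. Indeed, the trajectory after it leaves $\supp W_c$ is locally independent of $\tau$. So $\nabla\Phi(x;\tau,\omega(\tau))$ is constant at a point $x$ of it just beyond $\supp W_c$. By \eqref{eik} and (b), $\nabla\partial_\tau\Phi$ has rank two there, which forces $\partial_\tau\omega$ to be injective. Each triple therefore belongs to the set in \eqref{nullset} only for a null set of $\tau$. By Fubini's theorem, \eqref{nullset} vanishes for almost every $\tau$. Since $\eps$ and $\cK$ are arbitrary, $N$ has no mass over hitting points.

For $n=1$ we must show that $\xi_+(z)=\pm\xi$ only on a null set of $(\theta,\text{ray})$. The scattering map preserves Liouville measure. So the same Fubini argument applies, with Liouville measure on the diagonal $z'=z''$ in place of $\fm[Z']$.

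Finally, lines tangent to $\partial B$ form a null set. On points whose forward half-line misses $\overline B$, the operator $S$ carries $\xi$ to $\xi$. There $\{\xi'=-\xi\}$ is null by induction and \eqref{carry}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{deco}]
Take two words $Z,\tilde Z$ and put $Y=\mathcal O^*\alpha\mathcal O$. For smooth functions $\chi,\chi'$ of $(\theta,\omega,b)$, supported in a compact set of rays, define
\[
\qq(\chi',\chi)=\lim\EE\int_\Omega\alpha(\omega)\big\langle\tilde Z(\chi'ge_\omega),\,YZ(\chi ge_\omega)\big\rangle\,d\omega .
\]
This form is bounded on $L^2(\PP\otimes d\omega\,db)$. By \eqref{series} it suffices to show that $\qq(1,1)=0$, where $1$ denotes a function equal to one on the set $\cK$ of rays through $\supp g$ with direction in $\Omega$. We have $\chi ge_\omega=\chi^w(ge_\omega)+o(1)$ and $\int\|A(ge_\omega)\|^2d\omega=h^2\|AT\|_{\rm HS}^2$. A partition of unity in $\omega$ then gives
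\begin{equation}\label{dom}
\limsup\EE\int\|a_{\theta,\omega}^wA(\chi ge_\omega)\|^2d\omega\le C\int|a_{\theta,\bar\xi}(z')|^2|\chi(\theta,z)|^2\,d\fm[A]
\end{equation}
for bounded $A$ as above.

\emph{Step 1: $\qq(\chi',\chi)=0$ if the supports are disjoint.}
Choose $\varrho_{\theta,\omega}\in C_c^\infty(B)$, continuous in $(\theta,\omega)$ and supported in the foliated region. We require its time integral over the initial segment to be $1$ on $\supp\chi$ and $0$ on $\supp\chi'$. Let $j_0$ be a zero of the Bessel function $J_0$. For a unit vector $e$, a phase $\vartheta$ and a large fixed $n$, put
\[
W(x)=j_0\,\varrho_{\theta,\omega}(x)\cos(n\,e\cdot b(x)+\vartheta).
\]
Replacing $V$ by $V+hW$ in both words does not change the limit defining $\qq$. To see this, note that $\|S(V+hW)-S(V+hW')\|\le C\|W-W'\|_\infty$. By compactness and (W2) we can split the set of $(\theta,\omega)$ into finitely many boxes, on each of which $W$ is uniformly as close as we like to a fixed element of $\cW$. On each box \eqref{shift} applies.

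Let $q$ equal $1$ near the hitting points and be supported where $x\cdot\xi<0$. Let $W^\flat(z')$ be the time integral of $W$ along the trajectory through $z'$. By Egorov's theorem,
\[
S(V+hW)-S(V)=(e^{-iW^\flat}-1)^wS(V)q^w+o(1).
\]
For $j\ge2$ consider the word $Sq^wU_{j-1}Z_{j-1}$, with $z$ hitting and $\omega=\bar\xi$. By Lemma \ref{noreturn} and \eqref{carry}, almost surely for its measure, $\xi_+(z')\ne-\xi$ and $\xi_-(z')\ne\xi$. So the trajectory of $z'$ is nowhere tangent to the initial segments of direction $\omega$, which means that $\frac d{dt}b\ne0$ along it. For almost every $e$ we then have, almost surely, $e\cdot\frac d{dt}b\ne0$ for almost every $t$. Fix such an $e$. The Riemann--Lebesgue lemma gives $W^\flat(z')\to0$ almost surely as $n\to\infty$, uniformly in $\vartheta$. For the first factor $S$, the same reasoning applies to the part of the trajectory after its initial segment.

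Replace the factors one at a time and use \eqref{dom}. Only the phase acquired on the initial segment survives, so
\[
\qq(\chi',\chi)=\qq\big(\chi',e^{-ij_0\cos(ne\cdot b+\vartheta)}\chi\big)+o_{n\to\infty}(1).
\]
The mean over $\vartheta$ of the exponential is $J_0(j_0)=0$. This proves Step 1.

\emph{Step 2.}
By Step 1, $\qq$ is the form of multiplication by a bounded function. With the functions of Lemma \ref{fresh} we get $\qq(1,1)=\sum_c\qq(\chi_c,\chi_c)+O(\eps)$. Apply (c), \eqref{dom} and \eqref{shift}, and average over $\tau$ against a smooth probability density $\varphi_c$ with very small support. With a total error $O(\sqrt\eps)$, the $c$-th term becomes $\lim\EE\int\alpha(\omega)\mathcal J(\omega)\,d\omega$, where
\[
\mathcal J(\omega)=\int\varphi_c(\tau)\big\langle v_{\tau,\omega},\tilde Z'(V)^*YZ'(V)v_{\tau,\omega}\big\rangle d\tau,\qquad v_{\tau,\omega}=S(V_\tau)\big(\chi_c(V_\tau)ge_\omega\big).
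\]
The operator $S\cM^\circ$ annihilates functions supported in $B_{10}$, up to $O(h)$. So the WKB construction moves the source along the initial segments past $\supp W_c$, which the trajectories never meet again. Hence $v_{\tau,\omega}=S(V)(ae^{i\Phi/h})+o(1)$, where $a$ and $\Phi$ are smooth in $(x,\tau,\omega)$ and $a$ is supported beyond $\supp W_c$. Up to $o(1)$,
\[
\mathcal J(\omega)=\iiint\varphi_c(\tau)\,Y'(x,x')\,\overline{a(x)}\,a(x')\,e^{i\Psi/h}\,dx\,dx'\,d\tau,\qquad\Psi=\Phi(x')-\Phi(x).
\]
Here $Y'$ is a bounded operator that depends on neither $\tau$ nor $\omega$.

On $\supp a$, the function $\partial_\omega\Phi$ is constant along segments. By \eqref{eik} and (b), $\partial_\tau\Phi$ is a coordinate system on the set of these segments. So $\partial_\omega\Phi$ is a smooth function of $\partial_\tau\Phi$, and therefore $\partial_\omega\Psi=\mathbf B\,\partial_\tau\Psi$ for a smooth matrix $\mathbf B(x,x',\tau,\omega)$. Differentiate the last integral in $\omega$ and integrate by parts in $\tau$. The factor $1/h$ disappears. What remains is the trace of $e^{-i\Phi/h}Y'e^{i\Phi/h}$ against a smooth compactly supported kernel, and this is $O(1)$.

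Thus $\mathcal J$ is, up to $o(1)$, uniformly Lipschitz. Since $\alpha\to0$ weakly, the limit is zero. Finally let $\eps\to0$.
\end{proof}

\section{Eigenmodes Near a Scatterer}\label{s:near}

We now fix the energy and treat the coupling constant of $W_0$ as the eigenvalue. The eigenvalues of $H+h\mu W_0$ form analytic branches with $dE_j/d\mu=h\langle\phi_j,W_0\phi_j\rangle$. This derivative is positive by unique continuation. In particular, for given $(E,k)$ the operator $P$ is invertible for almost every $\theta$. The operator $W_0^{1/2}P^{-1}W_0^{1/2}$ on $L^2(B)$ is then compact, self-adjoint and injective. So there are solutions
\[
(P+\mu_lW_0)\psi_l=0\quad\text{such that the $W_0^{1/2}\psi_l$ form an orthonormal basis of $L^2(B)$.}
\]
Write $\sum'$ for the sum over $0\le\mu_l\le1$. If $F\ge0$ satisfies $F(E,t\phi)=|t|^2F(E,\phi)$, then changing variables along each branch gives
\begin{equation}\label{coarea}
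\int_0^1\sum_jF\big(E_j(\mu),\phi_j(\mu)\big)\,d\mu=\frac1h\int{\sum_l}'F(E,\psi_l)\,dE .
\end{equation}
For all but countably many $\mu$, the compression of $W_0$ to each eigenspace is scalar. So the $\psi_l$ can be taken proportional to the chosen $\phi_j$.

Let $c_l\in[-1,1]$ be measurable weights, which may depend on all the parameters. Define
\[
\bb(v,v')=\EE{\sum_l}'c_l\langle v,\psi_l\rangle\langle\psi_l,v'\rangle,\qquad[v]^2=\EE{\sum_l}'|\langle v,\psi_l\rangle|^2,
\]
so that $|\bb(v,v')|\le[v][v']$. Put $\cT_R=h^2\EE\sum_{|\mu_l|\le R}\|\Gamma^{1/2}\psi_l\|^2$. From \eqref{coarea} and the heat kernel bound,
\begin{equation}\label{mass}
\int_\RR[v]^2dE=h\|v\|^2,\qquad\int\cT_R\,dE\le CR\quad(1\le R\le1/h).
\end{equation}
Here and below, an unmarked integral in $E$ is over a fixed compact interval of positive energies.

Call $(E,k)$ \emph{tame} along a subsequence if every $\cT_R$ is bounded along it. We shall use the following \emph{selection principle}. If sets $\mathcal E_h$ of pairs $(E,k)$ have measure at least $\kappa>0$, then some pair lies in $\mathcal E_h$ along a subsequence and is tame along it. Indeed, by Markov's inequality we can remove sets $\{\cT_R>C_R\}$ of total measure $\kappa/4$, and some point lies in infinitely many of the remaining sets. In the same way we may impose countably many further conditions, provided that the $j$-th fails on a set of measure less than $2^{-j-2}\kappa$ once $h$ is small enough.

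We normalise $db$ to be $\sqrt{2E}/2\pi$ times Lebesgue measure, and put $g^\flat(b)=\int g(b+tp(\omega))\,dt$. An \emph{admissible family} $\cG=(\cG_\omega)$ consists of sets of functions, bounded in $C^\infty$ uniformly in $\omega$. The functions in $\cG_\omega$ are supported in $\mathcal C_\omega^\pm$, at a fixed positive distance from its boundary, and the sign is the same throughout. Put
\[
\Delta_\cG(F;p)=\sup_{g,g'\in\cG_{\bar p}}\Big|\bb(ge_p,g'e_p)-\int F(\bar p,b)\,\overline{g^\flat}\,g'^\flat\,db\Big| .
\]
Complex conjugation exchanges the incoming and outgoing sides and replaces $k$ by $-k$. So in the next two proofs we treat only the incoming side.

\begin{lem}\label{flux}
For every admissible family,
\[
\sup_\omega\sup_{g\in\cG_\omega}\big|[ge_\omega]^2-\|g^\flat\|^2\big|\to0,
\]
both at tame points and in $L^1(dE\,dk)$. At tame points, inserting a continuous weight $\Theta(\theta)\ge0$ in $[\,\cdot\,]^2$ multiplies the limit by $\EE\Theta$.
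\end{lem}

\begin{proof}
On the foliated region write $dx=2\pi J\,dt\,db$, and let $\ell=\int^tW_0\,dt$. Take $\varphi\in C_c^\infty(0,\ell_0)$ with $\ell_0$ small. Put $\hat\varphi(\mu)=\int e^{i\mu\ell}\varphi(\ell)\,d\ell$ and
\[
v=J^{-1/2}g^\flat\,W_0\,\varphi(\ell)\,e^{i\Phi/h}\in C_c^\infty(B).
\]
Parseval's identity gives
\begin{equation}\label{pars}
\sum_l|\langle\psi_l,v\rangle|^2=\|\hat\varphi\|^2\|g^\flat\|^2,\qquad\sum_l\mu_l^2|\langle\psi_l,v\rangle|^2=\|W_0^{-1/2}PW_0^{-1}v\|^2\le C .
\end{equation}
On functions $J^{-1/2}Ae^{i\Phi/h}$, the operator $i(P+\mu W_0)$ acts as $A\mapsto\partial_tA+i\mu W_0A+O(h)$. The amplitude of $v-\hat\varphi(\mu)ge_\omega$ has zero integral against $e^{i\mu\ell}dt$ on each segment. Two steps of the WKB construction therefore give
\[
v-\hat\varphi(\mu)ge_\omega=(P+\mu W_0)u_\mu+h\,a_\mu e^{i\Phi/h}+O(h^2).
\]
All terms are supported in $B_{10}$, and $a_\mu$ is smooth in $\mu$ and supported in a compact subset of $B$. Pair this with $\psi_l$ at $\mu=\mu_l$. Bound the term with $a_\mu$ by Sobolev's inequality in $\mu$ and Bessel's inequality. The result is
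\begin{equation}\label{wkb}
\EE\sum_{|\mu_l|\le R}\big|\langle\psi_l,v\rangle-\hat\varphi(\mu_l)\langle\psi_l,ge_\omega\rangle\big|^2\le C_Rh^2(1+\cT_R).
\end{equation}

Choose $\varphi$ with $\hat\varphi\ne0$ on $[-R,R]$. Then $\sum_{|\mu_l|\le R}|\langle\psi_l,ge_\omega\rangle|^2$ is at most a constant, plus a term of mean $O(h^2(1+\cT_R))$. Translating all the $\mu_l$ by $t$ amounts to translating $\theta_0$ by $-ht$. So at a tame point, every limit of the measures $\EE\,\Theta\sum_l|\langle\psi_l,ge_\omega\rangle|^2\delta_{\mu_l}$ is a multiple of Lebesgue measure. By \eqref{pars} and \eqref{wkb}, the multiple is $\|g^\flat\|^2\EE\Theta$. The argument allows $\omega$ and $g$ to vary with $h$, so the convergence is uniform.

The selection principle now gives convergence in measure. The bound $[ge_\omega]^2\le C+Ch^2\cT_1$ upgrades this to convergence in $L^1$.
\end{proof}

\begin{prop}\label{symbol}
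At a tame point there are, along a subsequence, functions $f^\pm(\theta,\omega,b)$ with $|f^\pm|\le1$ and the following properties. For almost every $\theta$ and trajectory, the value of $f^-$ on its incoming ray equals the value of $f^+$ on its outgoing ray. Moreover, let $|\Theta|\le1$ be continuous, form $\bb$ with the weights $\Theta(\theta)c_l$, and put $F^\pm=\EE(\Theta f^\pm)$. Then
\[
\int\Delta_\cG(F^\pm;p(\omega))\,d\omega\to0
\]
for every admissible family on the corresponding side.
\end{prop}

\begin{proof}
Define a signed measure $\nu$ over $B_{10}$ by
\[
\int\Theta a\,d\nu=\lim h^2\EE\,\Theta{\sum_l}'c_l\langle\psi_l,a^w\psi_l\rangle .
\]
It lives on the energy shell and is invariant under the flow of $V$. Take $g$, $\Omega$ and $T$ as in Section \ref{s:coll}. For bounded real $\alpha$ put $Y=T\alpha T^*$. Then
\begin{equation}\label{test}
\int\alpha\,\bb(ge_\omega,ge_\omega)\,d\omega=h^2\EE\,\Theta{\sum_l}'c_l\langle\psi_l,Y\psi_l\rangle .
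\end{equation}
First let $\alpha$ be fixed, smooth and supported inside $\Omega$. Extend it to a compactly supported function of $\xi$. Then $Y$ is a constant multiple of $\int g\,\alpha(hD)e^{-itP_0}\bar g\,dt$, and only bounded times contribute. By Egorov's theorem, \eqref{test} tends to a constant multiple of $\int\Theta\alpha\,g\,\overline{g^\flat}\,d\nu$. When $c_l=1$, Lemma \ref{flux} therefore shows that $\nu$ is a fixed multiple of $\PP\otimes{}$Liouville measure on both cylinders. For general $c_l$, the measure $\nu$ has densities $f^\pm$ relative to that one, with $|f^\pm|\le1$. They agree along trajectories by invariance, and $\bb(ge_\omega,ge_\omega)$ tends weakly in $\omega$ to $\int F^-|g^\flat|^2db$.

It remains to prove that this convergence is strong. Polarisation and a finite net in $\cG$ then finish the proof, since Lemma \ref{flux} controls the approximation error. Let $\alpha=\alpha_h$ be the difference between $\bb(ge_\omega,ge_\omega)$ and its weak limit. By \eqref{test} it suffices to prove
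\begin{equation}\label{goal}
h^2\EE{\sum_l}'|\langle\psi_l,Y\psi_l\rangle|\to0 .
\end{equation}

Let $q$ be a symbol supported in the hitting points, with $q^wT=T+O(h^\infty)$. Propagation forwards into $B$ gives, uniformly for $0<\delta\le1$ and $|\zeta|\le2$,
\begin{equation}\label{propag}
\|q^wv\|\le C\big(\|W_0^{1/2}v\|+\|\cM v\|_{L^2(B_{10})}+h\|v\|_{L^2(B_{10})}\big).
\end{equation}
We claim that
\begin{equation}\label{bounded}
\limsup h^2\EE\Tr(Y\,\re G\;Y\,\re G)\le C,
\end{equation}
where $\re G=(G+G^*)/2$ and $C$ is independent of $0<\delta\le1$ and of $\zeta$ with $\re\zeta>0$.

Write $\sG=T^*GT=\sG_0+\sG'$. The operator $\sG_0=T^*G_0^\circ T$ is bounded uniformly in $\delta$. The trace in \eqref{bounded} is a fixed linear combination of $\Tr(\alpha\sG'^*\alpha\sG')$, of $\Tr(\alpha\sG_0^*\alpha\sG_0)$, and of the real parts of
\[
\Tr(\alpha\sG\alpha\sG)\qquad\text{and}\qquad\Tr(\alpha\sG_0^*\alpha\sG).
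\]
After applying $h^2\EE$, the first of these four tends to zero by Proposition \ref{deco}, and the second is $O(1)$. The last two become bounded holomorphic functions of $\zeta$. By \eqref{shift}, their limits are invariant under imaginary translations, so they are constant. We may thus evaluate them at $\zeta=1$. There $v=Gq^wv_0$ satisfies $\|W_0^{1/2}v\|^2\le\|v_0\|\|q^wv\|$. With \eqref{propag} this gives $\limsup\|q^wGq^w\|\le C$, and so $\limsup h\|\sG\|_{\rm HS}\le C$. The claim follows.

Now fix a small $\epsilon>0$. Take $\delta=\epsilon^2$ and $\zeta=\epsilon+i\mu$, with $\mu\in\epsilon\ZZ\cap[0,1]$. Assign to each $l$ one such $\mu$ with $|\mu-\mu_l|\le\epsilon$. Then
\[
\psi_l=(\zeta-i\mu_l)GW_0\psi_l+v_l,\qquad v_l=\delta G\Gamma\psi_l .
\]
The real part of $\langle v_l,\cM v_l\rangle$ shows that $\|\Gamma^{1/2}v_l\|\le\|\Gamma^{1/2}\psi_l\|$ and $\|W_0^{1/2}v_l\|\le\sqrt\epsilon\,\|\Gamma^{1/2}\psi_l\|$. Put $K_\mu=W_0^{1/2}G^*YGW_0^{1/2}$. By \eqref{propag}, for small $h$,
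\[
|\langle\psi_l,Y\psi_l\rangle|\le2\epsilon^2\big|\langle W_0^{1/2}\psi_l,K_\mu W_0^{1/2}\psi_l\rangle\big|+C\sqrt\epsilon\,\|\Gamma^{1/2}\psi_l\|^2 .
\]
Since $\epsilon GW_0G^*\le\re G$, the sum of the squares of the first terms is at most
\[
4\epsilon^4\sum_\mu\|K_\mu\|_{\rm HS}^2\le4\epsilon^2\sum_\mu\Tr(Y\,\re G\;Y\,\re G).
\]
There are $O(1/\epsilon)$ values of $\mu$, and $h^2\EE\sum'1\le C\cT_1$. By Cauchy--Schwarz and \eqref{bounded}, the upper limit of \eqref{goal} is $O(\sqrt\epsilon)$.
\end{proof}

\section{Equidistribution in Momentum Space}\label{s:mom}

Let $\cD_p=p\cdot\nabla-\frac{ih}2\Delta$, so that $iP_0(ue_p)=(\cD_pu+is_pL^{-3}u)e_p$. For $w\in C_c^\infty(B_{10})$ put
\[
u_p^w=\sum_{\beta\in\cL\setminus0}\frac{\hat w(\beta)e^{i\beta\cdot x}}{i\sigma_\beta(p)},\qquad u_p=\sum_{\beta\in\cL\setminus0}\frac{(1+|\beta|^2)^{-5}e^{i\beta\cdot x}}{i\sigma_\beta(p)},
\]
where $\hat w(\beta)=\int we^{-i\beta\cdot x}dx$. Then $\cD_pu_p^w=w-L^{-3}\int w$.

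Let $\cP_M$ be the set of $M$-sparse $p$ with $\|\Gamma^{1/2}u_p\|\le M$. By Lemma \ref{A1}, $|\cP\setminus\cP_M|\to0$ as $M\to\infty$, uniformly in $h$ and $L$. Since $u_p^w=u_p*(1-\Delta)^5w$, the functions $u^w_p$ with $p\in\cP_M$ are bounded in $C^\infty(B_{10})$. By \eqref{mass},
\begin{equation}\label{smass}
\int_\RR[L^{-3}e_p]^2ds=1,\qquad\int_\RR[L^{-3}u_p^we_p]^2ds\le C_wM^2\quad(p\in\cP_M).
\end{equation}

Write $\sum^*$ for the sum over $p\in\Lambda_k\cap\cP_M$ with $|s_p|\le X$. The caps of radius $h$ about these $\bar p$ have overlap $O_{M,X}(1)$. For $\omega$ in such a cap, $e_p=e^{i\beta\cdot x}e_\omega$ with $\beta=O(1)$ and $\beta\cdot\omega=o(1)$. So for continuous $F$ there is a larger admissible family $\cG'$ with
\begin{equation}\label{T1}
h^2{\sum}^*\Delta_\cG(F;p)\le C_{M,X}\int\Delta_{\cG'}(F;p(\omega))\,d\omega+o(1).
\end{equation}
Next, for any smooth family $g_p\in C_c^\infty(B_{10})$,
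\begin{equation}\label{T2}
\iint h^2{\sum}^*\sup_{\|u\|_{C^2(B_{10})}\le1}[ug_pe_p]^2\,dE\,dk\le C_{M,X}\sup_p\|g_p\|^2+o(1).
\end{equation}
To see this, fix $\omega$ and $k$. On an energy interval of length $h$, the function $e_\omega$ is a fixed plane wave times $e^{it\omega\cdot x}$, with $t=O(1)$. Expanding this factor in a power series and using \eqref{mass} gives $\int[ge_\omega]^2dE\le C\|g\|^2$. Now expand $u$ in a Fourier series on a fixed cube, apply Cauchy--Schwarz with the summable weights $(1+|m|)^{-4}$, and average over the caps.

We now write down Green's formula. Let $\eta>0$ and $\omega=\bar p$. Put $\chi=\chi_\perp(|x_\perp|)\chi_\parallel(x\cdot\omega)$. Here $\chi_\perp$ equals $1$ on $[0,1]$ and vanishes beyond $1+\eta$, while $\chi_\parallel$ equals $1$ on $[-2,2]$ and is supported in $[-3,3]$. Let $0\le\chi_0\le1$ be a smooth radial function of $x_\perp$, supported in $|x_\perp|<1$ and equal to $1$ for $|x_\perp|\le1-\eta$. Replacing $\chi_\perp$ by $\chi_0$ in $p\cdot\nabla\chi$ gives a decomposition
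\[
p\cdot\nabla\chi=g^--g^++g^{\rm gr},\qquad(g^\pm)^\flat=\chi_0+o(1),\qquad\|g^{\rm gr}\|^2\le C\eta ,
\]
in which $g^\pm$ is admissible on the side $\pm$. Each $\psi_l$ solves the free equation outside $B$, so $[P_0((1-\chi)ue_p)]=0$ for smooth periodic $u$. Take $u=1$, and then $u=u_p^w$ with $w$ admissible and supported in $\{x\cdot\omega<-3\}$. We obtain
\begin{align}
(g^--g^+)e_p&\approx is_pL^{-3}e_p,\label{G1}\\
(g^--g^+)u_p^we_p&\approx we_p-\Big(\int w\Big)L^{-3}e_p+is_pL^{-3}u_p^we_p .\label{G2}
\end{align}
The sign $\approx$ means that the difference $d_p$ satisfies $\limsup\iint h^2\sum^*[d_p]^2\,dE\,dk\le C_{M,X,w}\,\eta$. This follows from \eqref{T2}, because $d_p$ consists of the term with $g^{\rm gr}$ and of terms whose amplitudes are $o(1)$ in $C^2$.

\begin{lem}\label{twist}
Fix $E$. For almost every $\theta$, any measurable function on $\Sph$ that takes the same value at the initial and final directions of almost every trajectory is almost everywhere constant.
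\end{lem}

\begin{proof}
It suffices to show that every $\omega$ has an untrapped ray at which $\partial\xi_+/\partial b$ has rank two. The two directions are then local coordinates on rays. So the function is almost everywhere constant near $\omega$, and $\Sph$ is connected.

The potential vanishes to infinite order on $\partial B$, uniformly in $\theta$. So $\Phi$ extends along the rays with $|b|$ close to $1$, up to a transversal plane behind $B$. The rank is two exactly where the Hessian of $\Phi$ on this plane is invertible. Near a given $(\theta,\omega)$, consider the Hessians at three distinct points of the plane. By \eqref{eik} and (W2), finitely many $\theta_j$ vary this triple of symmetric matrices submersively. Fix the other $\theta_j$. The set where all three determinants vanish is then a finite union of submanifolds of codimension at least $3$. Its projection along the two-dimensional variable $\omega$ is null. Fubini's theorem and compactness finish the proof.
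\end{proof}

\begin{prop}\label{local}
There are numbers $c=c_h(E,k)\in[-1,1]$ such that, for every admissible incoming family, $\int\Delta_\cG(c;p(\omega))\,d\omega\to0$ in $L^1(dE\,dk)$.
\end{prop}

\begin{proof}
Fix one nonzero $g\ge0$ and a cap $\Omega$ as in Section \ref{s:coll}, and put
\[
c=\int_\Omega\bb(ge_\omega,ge_\omega)\,d\omega\Big/\int_\Omega[ge_\omega]^2d\omega ,
\]
with $0/0=0$. By Lemma \ref{flux} it is enough to prove convergence in measure. Let $\varphi\ge0$ be a smooth probability density on $[-1,1]$ and let $0<\gamma<1$. We first record two estimates on average over $(E,k)$.

\emph{Pairs.} Give the pair $p$, $p'=p+h\beta$ in $\Lambda_k$, with $0<|\beta|\le1$, the weight $h^2\gamma^{-2}\varphi(s_p/\gamma)\varphi(\sigma_\beta(p)/\gamma)$. Define its defect to be $1$ if $p$ or $p'$ lies outside $\cP_M$. Otherwise define it to be
\[
\min\big(1,[(g^--g^+)e_p]+[(g^--g^+)e_{p'}]\big).
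\]
The integral over $(E,k)$ of the weighted sum of the defects tends to zero when $h\to0$, $\eta\to0$, $M\to\infty$ and $\gamma\to0$, in this order. Indeed, by \eqref{unfold} and Lemma \ref{A1}(ii), the pairs that leave $\cP_M$ contribute $O(\gamma^{-1}|\cP\setminus\cP_M|^{1/2})$. For the others use \eqref{G1}. By \eqref{unfold}, \eqref{smass} and Lemma \ref{A1}(i), the term $s_p^2[L^{-3}e_p]^2$ contributes at most
\[
C\int_\cP\#\{0<|\beta|\le1:|\sigma_\beta(p)|\le\gamma\}\,dp\le C\gamma .
\]
The same holds for $p'$.

\emph{Single momenta.} Fix a cap $\Omega'$ and a function $w$ with $\int w=0$, supported in $\mathcal C^-_\omega\cap\{x\cdot\omega<-3\}$ for all $\omega\in\Omega'$. Give each $p$ with $\bar p\in\Omega'$ the weight $h^2\gamma^{-1}\varphi(s_p/\gamma)$. Define its defect to be $1$ if $p\notin\cP_M$. Otherwise define it to be
\[
\min\big(1,\ M[(g^--g^+)e_p]+[(g^--g^+)u_p^we_p-we_p]\big).
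\]
By \eqref{G1}, \eqref{G2} and \eqref{smass}, the integrated weighted defect is at most $C|\cP\setminus\cP_M|+CM\sqrt\gamma$ once we let $h\to0$ and then $\eta\to0$.

Suppose now that convergence in measure fails. By the selection principle and Markov's inequality, we find a tame $(E,k)$ and a subsequence with the following properties.
\begin{itemize}
\item $\int\Delta_\cG(c;p(\omega))\,d\omega$ stays away from zero.
\item For pairs, and for each $(\Omega',w)$ in a countable dense collection, there is a sequence of parameters $(\gamma,M,\eta)$ with $\eta\to0$ along which the upper limit in $h$ of the weighted defect tends to zero.
\item For each of these $\gamma$, the weighted directions $\bar p$ equidistribute on $\Sph$, and the weighted pairs $(\bar p,\beta)$ equidistribute on $\{\beta\perp\omega,\ 0<|\beta|<1\}$. This uses Lemmas \ref{A2} and \ref{A3}.
\end{itemize}
Take $f^\pm$, $\Theta$ and $F^\pm$ as in Proposition \ref{symbol}.

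By Lemma \ref{flux}, $[g^\pm e_p]\le C+o(1)$ with $C$ independent of $\eta$. So for each pair,
\[
|\bb(g^-e_p,g^-e_{p'})-\bb(g^+e_p,g^+e_{p'})|
\]
is at most a constant times its defect. We have $e_{p'}=e^{i\beta\cdot x}e_p$ with $\beta\cdot p=o(1)$. Apply Proposition \ref{symbol} and \eqref{T1}, with $F^\pm$ replaced by continuous approximations in $L^1$. These can be made arbitrarily good after $(\gamma,M,\eta)$ has been fixed. The two terms may then be replaced by $\int F^\mp\chi_0^2e^{i\beta\cdot b}db$. Equidistribution of the pairs yields
\[
\int_{\Sph}\int_{\beta\perp\omega,\ |\beta|<1}\Big|\int(F^--F^+)(\omega,b)\,e^{i\beta\cdot b}\,db\Big|\,d\beta\,d\omega=0 .
\]
The inner integral is entire in $\beta$, so $F^-=F^+$.

Similarly, for a single momentum and $u=u_p^w$, the quantity
\[
\big|\bb(g^-e_p,we_p)-\bb(g^-e_p,g^-ue_p)+\bb(g^+e_p,g^+ue_p)\big|
\]
is at most a constant times the defect, whenever that is less than $1$. On $\supp\chi$ we have $p\cdot\nabla u=o(1)$, so $(g^-u)^\flat=(g^+u)^\flat+o(1)$. Since $F^-=F^+$, the last two terms cancel in the limit. The first term is bounded, so equidistribution of the directions gives $\int F^-(\omega,b)w^\flat(b)\,db=0$ for almost every $\omega\in\Omega'$. The functions $w^\flat$ are dense among the functions of mean zero on the disc. Hence $F^-$ does not depend on $b$.

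This holds for every $\Theta$, so $f^-=f^+$ is a function of $(\theta,\omega)$ alone. By Proposition \ref{symbol} and Lemma \ref{twist}, it is a function of $\theta$ alone. For $\Theta=1$, then, $F^-$ is a constant and $c$ converges to it. Now Proposition \ref{symbol} contradicts the first property above.
\end{proof}

Proposition \ref{local} concerns incoming waves, whereas \eqref{G1} also involves an outgoing one. We convert the latter by letting it travel until it reaches a scatterer again.

\begin{lem}\label{return}
Fix $M$, $X$, the family $g^+$ and $\eps>0$. There are functions $v_{p,s}$, defined for $p\in\cP$ and $|s|\le X$ and lying in an admissible incoming family, such that $\|\nabla_pv_{p,s}\|=O(L^3)$ and
\[
\limsup\int_{\cP_M}\int_{-X}^X[(g^+-v_{p,s})e_p]^2\,ds\,dp\le\eps .
\]
\end{lem}

\begin{proof}
Let $\delta>0$ be small and put $K=\delta^{-1/2}$. We place an absorber in front of the scatterer. Let $Q=q^w$, where
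\[
q(x,\xi)=\sqrt K\,q_1(|x_\perp|)\,q_2(x\cdot\bar\xi)\,q_3(|\xi|)
\]
and $x_\perp$ is taken relative to $\bar\xi$. The cutoff $q_1$ equals $1$ on $[0,1+2\delta]$ and vanishes beyond $1+3\delta$. The cutoff $q_2$ is supported in $(-5,-4)$ and equals $1$ on the middle half of this interval. The cutoff $q_3$ equals $1$ near $\cP$. Define $q_0$ and $Q_0$ in the same way, but with a cutoff supported in $[0,1)$ and equal to $1$ on $[0,1-\delta]$ in place of $q_1$. By \eqref{coarea},
\begin{equation}\label{edge}
\int h^2\EE{\sum_l}'\|(Q-Q_0)\psi_l\|^2dE\le h^3\|Q-Q_0\|_{\rm HS}^2\le CK\delta .
\end{equation}

Put $G_a=(\delta\Gamma+Q^*Q+iP_0)^{-1}$. Let $v=\sum^*z_pg^+e_p$ with $\sum|z_p|^2=1$, and let $u=G_av$. By \eqref{bessel}, $\|v\|\le C$. In what follows $C$ may depend on $M$, $X$ and $g^+$, but not on $\delta$.

Follow a ray with $|b|\le1+2\delta$ backwards, from a point downstream, to the middle of the absorber. On the way the amplitude is damped by a factor $e^{-c_1K}$, with $c_1>0$. Duhamel's formula and Egorov's theorem thus give $|\langle v,u\rangle|\le C(1+\|Qu\|)+o(1)$. Since
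\[
\delta\|\Gamma^{1/2}u\|^2+\|Qu\|^2=\re\langle v,u\rangle ,
\]
both terms on the left are $O(1)$. Let $\tilde\chi\in C_c^\infty(B_{1+\delta})$ equal $1$ on $B$, with gradient $O(1/\delta)$. Backward rays from $B_{1+\delta}$ reach the absorber without meeting the wavefront set of $v$. So the same argument gives $\|[P_0,\tilde\chi]u\|\le C\delta^{-1}e^{-c_1K}+o(1)$.

Now expand $\langle\psi_l,iP_0(1-\tilde\chi)u\rangle=0$. For small $\delta$ and then small $h$, we get
\[
|\langle\psi_l,v-Q_0^*QG_av\rangle|\le C\sqrt\delta\,\|\Gamma^{1/2}\psi_l\|+C\|(Q-Q_0)\psi_l\| .
\]
Take the supremum over $(z_p)$, square, and sum over $l$. By \eqref{unfold}, \eqref{mass} and \eqref{edge},
\[
\limsup\int_{\cP_M}\int_{-X}^X\big[g^+e_p-Q_0^*QG_a(g^+e_p)\big]^2ds\,dp\le C\sqrt\delta .
\]

It remains to identify the second term. Let $u_{p,s}$ be the periodic solution of
\[
\big(\delta\Gamma+q(x,p)^2+\cD_p+isL^{-3}\big)u_{p,s}=g^+,
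\]
and put $v_{p,s}=q_0(x,p)q(x,p)u_{p,s}$. With a general right side $F$, this equation gives $\delta\|\Gamma^{1/2}u\|\le\|\Gamma^{-1/2}F\|$. Differentiate it in $x$ and use $|\partial^\alpha\Gamma|\le C_\alpha\Gamma$. This bounds every norm $\|\Gamma^{1/2}\partial^\alpha u_{p,s}\|$, uniformly in $h$ and $L$, so the $v_{p,s}$ are admissible. Differentiating in $p$ produces the right side $-\nabla u_{p,s}$, plus bounded terms supported in $B_{10}$. Since $\Gamma^{-1}\le CL^3$, we get $\|\nabla_pv_{p,s}\|=O(L^3)$.

The same estimates hold with $e_{-p}Q^*Qe_p$ in place of $q(x,p)^2$, and these two operators differ by $O(h)$ on smooth amplitudes. Hence $Q_0^*QG_a(g^+e_p)=(v_{p,s}+O_{C^2}(h))e_p$. The remainder is negligible by \eqref{T2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Section \ref{s:loc} we may assume that $a=a(\omega)$ is real with mean zero. Let $c_l$ be the sign of $\langle\psi_l,\Op(a)\psi_l\rangle$, and put
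\[
\rho(p,s)=\bb(L^{-3}e_p,L^{-3}e_p),\qquad\rho_1(p,s)=[L^{-3}e_p]^2\ge|\rho(p,s)| .
\]
By \eqref{shift}, replacing $V$ by $V+h\mu W_0$ with $0\le\mu\le1$ changes $\EE D(a)$ by $O(h)$. So \eqref{coarea} and \eqref{unfold} give
\begin{equation}\label{final}
\EE D(a)\le C\iint_{E\in I}a(\bar p)\rho(p,s)\,dp\,ds+o(1).
\end{equation}
By \eqref{basic} we may restrict to $p\in\cP$. Let $\eps>0$, and choose $M$ with $|\cP\setminus\cP_M|\le\eps$. By \eqref{quasi} and Lemma \ref{trunc}, applied to a larger energy interval, we can choose $X$ so that $\rho_1$ has mass at most $\eps$ on $\cP\times\{|s|>X\}$.

To treat small $s$, use \eqref{G2} with $\int w=1$, for finitely many $w$ covering all directions. It expresses $L^{-3}e_p$ through $we_p$, $g^\pm u_p^we_p$ and $sL^{-3}u_p^we_p$. The first three are bounded by Lemma \ref{flux}, with limits independent of $\eta$, and the last is bounded by \eqref{smass}. Letting $h\to0$ and then $\eta\to0$, we see that $\rho_1$ has asymptotic mass at most $C_M\gamma$ on $\cP_M\times[-\gamma,\gamma]$. Choose $\gamma$ to make this less than $\eps$.

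On the remaining region $\cP_M\times\{\gamma\le|s|\le X\}$, use \eqref{G1} with small $\eta$, and then Lemma \ref{return}. They allow us to replace $L^{-3}e_p$ by the incoming wave $(is)^{-1}(g^--v_{p,s})e_p$, with an error whose seminorm is as small as we wish in $L^2(dp\,ds)$. Define, for $p\in\cP$,
\[
\varkappa(p,s)=s^{-2}\|(g^--v_{p,s})^\flat\|^2\ \ \text{if }\gamma\le|s|\le X,\qquad\varkappa(p,s)=0\ \ \text{otherwise}.
\]
By Lemma \ref{flux}, Proposition \ref{local} and \eqref{T1},
\begin{equation}\label{model}
\limsup\int_{\cP_M}\int_\RR\big(|\rho_1-\varkappa|+|\rho-c(E,k)\varkappa|\big)\,ds\,dp\le C\eps .
\end{equation}

Let $m(p)=\int\varkappa\,ds$, and normalise $\varkappa$ to a probability density in $s$:
\[
\tilde\varkappa=\frac\varkappa{\max(1,m)}+\big(1-\min(1,m)\big)\mathbf 1_{[0,1]}(s).
\]
Then $\int|\tilde\varkappa-\varkappa|\,ds=|m-1|\le\int|\rho_1-\varkappa|\,ds$, by \eqref{smass}. So \eqref{model} also holds for $\tilde\varkappa$. It even holds with $\cP$ in place of $\cP_M$, since $\rho_1$ and $\tilde\varkappa$ both have mass one for every $p$. By \eqref{final} and \eqref{unfold},
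\[
\limsup\EE D(a)\le C\eps+C\limsup\int\!\!\int_I\Big|h^2\sum_{p\in\Lambda_k}a(\bar p)\tilde\varkappa(p,s_p)\Big|\,dE\,dk .
\]
The function $\tilde\varkappa$ is bounded and satisfies $|\nabla_p\tilde\varkappa|=O(L^3)$, and $a$ has mean zero. So the last term vanishes by Lemma \ref{A2}. As $\eps$ was arbitrary, the theorem follows.
\end{proof}

\appendix
\section{Lattice Points}

\begin{lem}\label{A1}
The following hold uniformly in $h$ and $L$.
\begin{enumerate}
\item[(i)] $\int_\cP\#\{\beta\in\cL:0<|\beta|\le R,\ |\sigma_\beta(p)|\le X\}\,dp\le CXR^2$ for all $R,X>0$.
\item[(ii)] The function $\#\{\beta\in\cL:|\beta|\le1,\ |\sigma_\beta(p)|\le1\}$ is bounded in $L^2(\cP)$.
\item[(iii)] $|\{p\in\cP:\|\Gamma^{1/2}u_p\|>M\}|\to0$ as $M\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
The condition $|\sigma_\beta|\le X$ defines a slab of width $2X/(L^3|\beta|)$. Summing over $\beta$ gives (i).

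For nonzero $\beta,\beta'$ put $\pi(\beta,\beta')=L^{-6}/|\beta\times\beta'|$ if they are not parallel, and $\pi(\beta,\beta')=L^{-3}(|\beta||\beta'|)^{-1/2}$ if they are. We claim that
\begin{equation}\label{sum}
\sum_{|\beta|,|\beta'|\le R}\pi(\beta,\beta')\le CR^4\qquad(R\ge1).
\end{equation}
Write $\beta=2\pi m/L$ and $N=RL$. Consider the cylinder of length $2N$ and radius $t\le N$ about $\RR m$, centred at $0$. It contains $O(Nt^2)$ integer points if these span $\RR^3$, and $O(Nt)$ if they span a plane. An integer point off the axis is at distance at least $1/N$ from it. Summing dyadically gives $\sum_{m'}\operatorname{dist}(m',\RR m)^{-1}\le CN^2$. So the non-parallel pairs contribute $O(L^{-4}N^4)$. Parallel pairs are multiples of a primitive vector $m_0$, and they contribute at most
\[
CL^{-2}\sum_{|m_0|\le N}|m_0|^{-1}\Big(\sum_{j\le N/|m_0|}j^{-1/2}\Big)^2\le CL^{-2}N^2 .
\]
This proves \eqref{sum}. Two slabs with $X=1$ meet in $\cP$ in a set of measure $O(\pi(\beta,\beta'))$, so (ii) follows.

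For (iii), split $u_p=u'+u''$ according to
\[
\frac1{i\sigma}=\frac1{1+i\sigma}+\frac1{i\sigma(1+i\sigma)} .
\]
Let $\varphi\in C_c^\infty$ majorise $\mathbf 1_\cP$. We have
\[
\Big|\int\frac{\varphi(p)\,dp}{(1+i\sigma_\beta)(1-i\sigma_{\beta'})}\Big|\le C\pi(\beta,\beta').
\]
For parallel vectors this is Cauchy--Schwarz. Otherwise write $(1+i\sigma)^{-1}=\int_0^\infty e^{-t(1+i\sigma)}dt$, which bounds the left side by $L^{-6}\iint|\hat\varphi(t\beta-t'\beta')|\,dt\,dt'$. By \eqref{sum}, $\int_\cP|u'(x)|^2dp\le C$ for every $x$. Moreover
\[
\int_\cP\|u''\|_\infty^{2/3}dp\le\sum_{\beta\ne0}(1+|\beta|^2)^{-10/3}\int_\cP\frac{dp}{|\sigma_\beta(1+i\sigma_\beta)|^{2/3}}\le C\sum_{\beta\ne0}\frac{(1+|\beta|^2)^{-10/3}}{L^3|\beta|}\le C .
\]
Since $\int\Gamma\le C$, Markov's inequality gives (iii).
\end{proof}

In the last two lemmas $h\to0$ and $L\to\infty$.

\begin{lem}\label{A2}
Let the functions $\varkappa(p,s)$ be uniformly bounded and supported in $|s|\le X$. Suppose that $\int\varkappa\,ds=1$ and $|\nabla_p\varkappa|=O(L^3)$. Then for continuous $a$,
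\[
h^2\sum_{p\in\Lambda_k}a(\bar p)\varkappa(p,s_p)\to\frac{\sqrt{2E}}{(2\pi)^3}\int a\,d\omega\qquad\text{in }L^2(dE\,dk).
\]
\end{lem}

\begin{proof}
Integrate against a continuous compactly supported weight $\vartheta(E)$. The first moment converges by \eqref{unfold}. The second moment is
\[
\frac{h^2}{(2\pi)^3}\sum_{q\in\Lambda_0}\iint\vartheta\,a(\bar p)\,a(\overline{p+q})\,\varkappa(p,s)\,\varkappa\Big(p+q,\,s+\frac{L^3}h\big(q\cdot p+\tfrac12|q|^2\big)\Big)\,dp\,ds .
\]
By Lemma \ref{A1}(i), the terms with $|q|\le t$ contribute $O(t^2+h^2)$. For $|q|>t$, the variable $p$ is confined to a slab of width $O(hL^{-3}/t)$. Across this slab, $\varkappa$ changes by $O(h/t)$ through its first argument. So the $q$-th integral equals
\[
hL^{-3}\Big(\int\vartheta\,a(\bar p)\,a(\overline{p+q})\,\delta\big(q\cdot p+\tfrac12|q|^2\big)\,dp+o(1)\Big).
\]
The sum over $q$ is a Riemann sum. Letting $h\to0$ and then $t\to0$, we obtain the integral of $\vartheta$ against the square of the claimed limit.
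\end{proof}

\begin{lem}\label{A3}
Let $\varphi$ be a smooth probability density supported in $[-1,1]$. Let $F(\omega,\beta)$ be continuous, with compact support in $0<|\beta|<1$. Then, in $L^1(dE\,dk)$,
\[
h^2\sum_{p\in\Lambda_k}\sum_{\beta\in\cL}\varphi(s_p)\varphi(\sigma_\beta(p))F(\bar p,\beta)\to(2\pi)^{-6}\int_{\Sph}\int_{\omega^\perp}F\,d\beta\,d\omega .
\]
\end{lem}

\begin{proof}
The first moment against any continuous weight in $E$ converges, by \eqref{unfold} and a Riemann sum in $\beta$. By a partition of unity we may assume that $F\ge0$ is supported very near a point $(\omega_0,\beta_0)$ with $\beta_0\perp\omega_0$. By a further smooth partition, cut the directions near $\omega_0$ into $O(t^{-2})$ parallel strips of width $t^2$, which make an angle $\pi/4$ with $\beta_0$.

Let $N$ be the sum belonging to one strip, and let $\bar N=O(t^2)$ be its claimed limit. Let $N_M\le N$ be the sum obtained by truncating $\sum_\beta\varphi(\sigma_\beta(p))F(\bar p,\beta)$ at the height $M$. The second moment of $N_M$ is a sum over $p$ and $p+q$, which we split smoothly at $|q|\asymp t$. By the computation in Lemma \ref{A2}, the part with $|q|\le2t$ is asymptotically $O(M^2t^5)$.

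In the part with $|q|\ge t$ we drop the truncation. We are left with a sum over $(\beta,\beta',q)$ of integrals over $p$. In the limit these are concentrated where
\[
\beta\cdot p=0,\qquad\beta'\cdot(p+q)=0,\qquad|p+q|=|p| .
\]
On this set, $\det(\beta,\beta',q)=0$ only if $\beta'$ is parallel to the reflection of $\beta$ in $q^\perp$. But $q$ points almost along the strip, so this reflection is almost orthogonal to $\beta_0$, whereas $\beta'$ is close to $\beta_0$. By compactness the determinant is bounded away from zero, for fixed $t$. We can therefore use $\sigma_\beta(p)$, $\sigma_{\beta'}(p+q)$ and $s_{p+q}-s_p$ as variables of integration, with Jacobian $L^9h^{-1}|\det(\beta,\beta',q)|$. The sum over $(\beta,\beta',q)$ becomes a Riemann sum of a continuous compactly supported function. Its limit is the part of the integral of $\bar N^2$ that comes from $|q|\ge t$.

Expanding the square, we find
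\[
\limsup\iint(N_M-\bar N)^2\le CM^2t^5+Ct^2\limsup\iint(N-N_M).
\]
By Lemma \ref{A1}(ii), the sum of $\iint(N-N_M)$ over all strips is $O(1/M)$. By Cauchy--Schwarz the total error in $L^1$ is therefore $O(M\sqrt t+M^{-1/2})$. Let $t\to0$ and then $M\to\infty$.
\end{proof}

\end{document}
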